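\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{lemma}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bk}{\mathbf k}
\newcommand{\bxi}{\boldsymbol\xi}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fq}{\mathfrak q}
\newcommand{\tF}{\tilde F}
\newcommand{\xm}{|\xi|_{\max}}

\title{Finite depth gravity water waves beyond the cubic lifespan}
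\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study two dimensional gravity waves over a flat bottom, for initial data which have size $\epsilon$ in a Sobolev norm and are not localized. For every $N<14$ we prove that sufficiently regular solutions remain of size $\epsilon$ up to time $\epsilon^{-N}$. This improves the cubic lifespan $\epsilon^{-2}$ of Harrop-Griffiths, Ifrim and Tataru. It also exceeds the time scale $\epsilon^{-8}$ conjectured by Ifrim and Tataru for one dimensional cubic flows.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The subject of this article is the long time behavior of small gravity waves in two space dimensions. The fluid is inviscid, incompressible and irrotational, and at time $t$ it fills the region $\{x\in\R,\ -h<y<\eta(t,x)\}$. The gravity $g$ and the depth $h$ are fixed, and after rescaling space and time we take $g=h=1$. Let $\psi$ be the trace of the velocity potential on the surface, and let $G(\eta)$ be the Dirichlet to Neumann map with Neumann condition on the bottom. The equations are
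\begin{equation}\label{ww}
\left\{
\begin{aligned}
&\eta_t=G(\eta)\psi,\\
&\psi_t=-\eta-\frac12\psi_x^2+\frac{(G(\eta)\psi+\eta_x\psi_x)^2}{2(1+\eta_x^2)} .
\end{aligned}
\right.
\end{equation}
The vertical and horizontal velocities on the surface are
\[
B=\frac{G(\eta)\psi+\eta_x\psi_x}{1+\eta_x^2},\qquad V=\psi_x-B\eta_x .
\]
The energy $\frac12\int\eta^2+\psi G(\eta)\psi\,dx$ and the momentum $\int\eta\psi_x\,dx$ are conserved.

The local theory is well understood; see \cite{L,ABZ} and the references there. For the small data problem, Harrop-Griffiths, Ifrim and Tataru \cite{HGIT} used holomorphic coordinates and a modified energy to show that data of size $\epsilon$ give solutions up to time $c\epsilon^{-2}$. This extends the deep water result of \cite{HIT}. A basic difference between the two problems is that in finite depth there are arbitrarily small solitary waves. A KdV soliton of $L^2$ norm $\epsilon$ evolves precisely on the time scale $\epsilon^{-2}$, so on longer time scales the flow is not a perturbation of the linear one.

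More is known in deep water. There, small localized data give global solutions \cite{IP,AD}. Without localization one has the lifespan $\epsilon^{-3}$, see \cite{BFP,Wu}, and on the line Zheng \cite{Z} reached $\epsilon^{-4}$ using Strichartz estimates. Ifrim, Pineau and Tataru \cite{IPT} recently obtained global solutions for nonlocalized data in dimensions three and higher, again in deep water, and left two dimensions for future work. The preprint \cite{FM} also concerns large time existence for gravity waves; we have not been able to consult its text, and we make no comparison with it.

The general expectation for nonlocalized data is given by a conjecture of Ifrim and Tataru \cite{IT2}: one dimensional dispersive flows with conservative cubic nonlinearities should have solutions on the time scale $\epsilon^{-8}$. They proved this for semilinear and quasilinear Schr\"odinger flows \cite{IT2,IT3}, and they expect the exponent to be sharp for generic focusing flows. Our result shows that finite depth water waves live considerably longer.

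For an integer $s$ we measure the solution using the standard good unknown,
\[
\cN_s=\|\eta\|_{H^s}+\|\psi_x\|_{H^{s-1}}+\|\partial_x^s\psi-B\,\partial_x^s\eta\|_{H^{\frac12}} .
\]
For small data, $\cN_s\lesssim\|\eta\|_{H^{s+\frac12}}+\|\psi_x\|_{H^{s-\frac12}}$.

\begin{theorem}\label{t:main}
Let $N<14$. There is $s_0=s_0(N)$ such that for each integer $s\ge s_0$ there are $\epsilon_0,C_0>0$ with the following property. If $\cN_s(0)\le\epsilon\le\epsilon_0$, then the solution of \eqref{ww} exists on $[-\epsilon^{-N},\epsilon^{-N}]$, and on this interval
\[
\cN_s(t)\le C_0\epsilon .
\]
\end{theorem}

No spatial decay or low frequency vanishing is assumed beyond the finiteness of $\cN_s$, so solitary waves are allowed. In exchange for the longer lifespan we need many more derivatives than \cite{HGIT}, and our constants are not uniform in the infinite depth limit. The natural final goal would be global existence. We do not prove this, and we do not claim that the exponent $14$ is optimal.

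The exponent can be explained by a heuristic count. An envelope soliton of $L^2$ norm $\epsilon$ has amplitude $\epsilon^2$ and frequency width $\epsilon^2$. On such a wave, an $n$-linear integral whose symbol vanishes to order $p$ at the carrier frequency has size $\epsilon^{2(w-1)}$, where $w=n+p$. We call $w$ the \emph{weight}. If the time derivative of a modified energy has weight $w$, the energy should persist up to time $\epsilon^{-2(w-2)}$. A generic sextic term has weight $6$, which gives $\epsilon^{-8}$. But water waves are reversible, and this allows us to reach weight $9$. At that level there is a resonant six wave term which we cannot remove.

To turn this count into a proof we use density-flux identities and interaction Morawetz functionals with translations, following Ifrim and Tataru \cite{IT1,IT2,IT4}; the one dimensional Morawetz identities go back to \cite{PV,CGT}. Reversibility was used in normal form arguments in \cite{FG,BD}. Three further points are specific to this paper.
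\begin{itemize}
\item[(i)] We never estimate the KdV dynamics. All long waves are grouped into one momentum density, and we only use that they outrun the short waves. The momentum was used to prove local energy decay for water waves in \cite{AIT}.
\item[(ii)] A partial normal form, in the sense of Shatah \cite{S}, removes the harmonics and the mean flow which travel with a wave packet. Without this step our bilinear bounds would fail after time $\epsilon^{-6}$.
\item[(iii)] The self-interaction of a packet $f$ is measured by $\|\partial_x^3(f\bar f(\cdot+y))\|_{L^2_{t,x}}$. On solitons its square has weight $10$, and it stays essentially at its linear size up to time $\epsilon^{-14}$.
\end{itemize}
These arguments lose derivatives, so we use them only below a frequency $\epsilon^{-\delta}$. Above it we use the paralinearization of Alazard and M\'etivier \cite{AM}, a paradifferential normal form as in \cite{AD2}, and a ghost weight in the spirit of Alinhac \cite{Al}.

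The paper is organized as follows. Section~\ref{s:eq} sets up the equations, and Section~\ref{s:nf} contains the normal form. The corrected densities are constructed in Section~\ref{s:dens} and are used in Section~\ref{s:bi} to prove the bilinear estimates. High frequencies are treated in Section~\ref{s:high}, and the theorem is proved in Section~\ref{s:proof}. Two technical lemmas are proved in the Appendix.

\section{The equations near equilibrium}\label{s:eq}

\subsection{The local theory}
We use the following facts from \cite[Chapters 2--4]{L}. If $m\ge10$ and $\eta$ is small in $H^{m+2}$, then
\begin{equation}\label{G1}
\|G(\eta)f\|_{H^m}\lesssim\|f_x\|_{H^m},\qquad \int fG(\eta)f\,dx\approx\int fG(0)f\,dx .
\end{equation}
The gradient of the harmonic extension of $f$, as a function of $x$ and $z=y-\eta(x)$, is bounded in $H^m(\R\times(-\frac12,0))$ by $C\|f_x\|_{H^m}$. The shape derivative is
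\begin{equation}\label{G2}
d_\eta G(\eta)[\dot\eta]\psi=-G(\eta)(\dot\eta B)-\partial_x(\dot\eta V).
\end{equation}
For $s\geq 10$, data with small $\cN_s$ generate a unique solution on a unit time interval, with $\cN_s(t)\lesssim\cN_s(0)$. Additional regularity persists; see also \cite[Theorem 1]{HGIT}.

Fix an even cutoff $0\le\chi\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Let $T_fz$ be the paraproduct with symbol $\chi(10^3k/\xi)(1-\chi(\xi))$, where $k$ and $\xi$ are the frequencies of $f$ and $z$. Set
\[
\phi=\psi-T_B\eta,\qquad a=1+B_t+VB_x,\qquad \beta=\sqrt a-1 .
\]
The function $\partial_x^s\phi-(\partial_x^s\psi-B\partial_x^s\eta)$ is $O(\cN_s^2)$ in $H^1$. Hence for small solutions
\begin{equation}\label{equiv}
\cN_s\approx\|\eta\|_{H^s}+\|\phi_x\|_{H^{s-\frac12}} .
\end{equation}

\subsection{Parameters}
Choose $0<\kappa\le\frac12$ with $N\le14(1-\kappa)$, and put
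\[
r_0=\epsilon^{2-2\kappa},\qquad n_0=30,\qquad J=\lceil28/\kappa\rceil+1 .
\]
Until Section~\ref{s:proof} we consider a smooth solution on $[0,T]$ which satisfies
\begin{equation}\label{boot}
\cN_s(0)\le\epsilon,\qquad \sup_{[0,T]}\cN_s\le C_0\epsilon,\qquad T\le r_0^{-7}.
\end{equation}
We fix small constants, independent of $s$ and $\epsilon$, each sufficiently small in terms of the previous ones:
\[
1=\mu_0\gg\lambda_0\gg\mu_1\gg\lambda_1\gg\dots\gg\mu_J\gg\lambda_J\gg k_*\gg\theta\gg d\gg\tau .
\]
We also use two large frequencies, $M=\epsilon^{-\delta}$ and $L=M^{\delta_1}$, and the capped Sobolev weight
\[
\Lambda(\xi)=\min\{\la\xi\ra,M\}^s .
\]
When $C$ denotes an exponent or a loss of derivatives, it depends only on $N$, and in particular \emph{not on $s$}. Finitely many such exponents occur. We choose $\delta$, $\delta_1$, and then $s_0$, so that for all of them
\begin{equation}\label{param}
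M^C\le\epsilon^{-\kappa/2},\qquad L^C\le M^{1/4},\qquad L^{C-s}\le\epsilon^{100}.
\end{equation}
Implicit constants in estimates may depend on $N$, $s$ and $C_0$. In statements about supports, and in bounds which display the small constants above, they are absolute. Finally, $\epsilon$ is small in terms of everything else.

\subsection{Multilinear expansions}
Let
\[
c(\xi)=\Big(\frac{\tanh\xi}{\xi}\Big)^{\frac12},\qquad \omega(\xi)=\xi c(\xi),\qquad
u_\sigma=\frac12\big(\eta+\sigma c(D)\psi_x\big),\quad\sigma=\pm1 .
\]
The real functions $u_\pm$ are the right and left moving waves. The function $\omega$ is smooth and odd. For $\xi>0$ it is the geometric mean of $\xi$ and $\tanh\xi$, and therefore $\omega''<0$. Expanding at $0$ and at $\infty$ we get
\begin{equation}\label{omega}
\omega'(0)=1,\qquad \omega'(\xi)\approx\la\xi\ra^{-\frac12},\qquad -\omega''(\xi)\approx\xi\la\xi\ra^{-\frac52}\quad(\xi>0).
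\end{equation}

A \emph{mode} is a pair $\bxi=(\sigma,\xi)$. Its conjugate is $\bar\bxi=(\sigma,-\xi)$, and its group velocity is $v(\bxi)=\sigma\omega'(\xi)$. The \emph{distance} between two modes is $||\xi|-|\xi'||$ if $\sigma=\sigma'$, and is infinite otherwise. We reserve $\bk=(\sigma,k)$ for modes with $k>0$. For an $n$-tuple of modes we write
\[
\zeta=\sum\xi_i,\qquad\Omega=\sum\sigma_i\omega(\xi_i),\qquad \xm=\max|\xi_i| .
\]
If $\sigma_1=\sigma_2$ we also use the smooth function $v_{12}=\sigma_1(\omega(\xi_1)+\omega(\xi_2))/(\xi_1+\xi_2)$. A symbol $m$ of degree $n$ defines the operator
\[
\cL_m(u)(x)=(2\pi)^{-n}\sum_{\sigma_1,\dots,\sigma_n}\int e^{ix\zeta}m(\bxi_1,\dots,\bxi_n)\prod\hat u_{\sigma_i}(\xi_i)\,d\xi .
\]
We call $m$ \emph{tempered} if each of its derivatives is bounded by a power of $\la\xm\ra$. All symbols in Sections~\ref{s:eq}--\ref{s:bi} are tempered, uniformly in the parameters on which they depend. The corresponding operators act on Sobolev spaces with a loss of $C$ derivatives. We call $m$ \emph{even} if it is real and invariant under conjugation of all modes, and \emph{odd} if it is imaginary and changes sign. We will often use the following observation.
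\begin{equation}\label{parity}
\text{\emph{A symmetric odd symbol vanishes at tuples which are permutations of their conjugates.}}
\end{equation}

\begin{lemma}\label{l:exp}
Each of $u_t$, $V$, $\beta$, $\beta_t$ and $(1+\beta)^{-1}-1$ is a sum of tempered multilinear expressions in $u$ of degrees $1,\dots,n_0$, up to an error $O(\epsilon^{n_0+1})$ in $H^{s-C}$. In particular
\begin{equation}\label{u-eq}
\partial_tu_\sigma+i\sigma\omega(D)u_\sigma=\sum_{n=2}^{n_0}\cL_{F_n^\sigma}(u)+O_{H^{s-C}}(\epsilon^{n_0+1}).
\end{equation}
The symbols $F_n^\sigma$ may be taken symmetric and odd.
\end{lemma}

\begin{proof}
Consider the expressions built from $\eta$ and $\psi_x$ using $\partial_x$, $c(D)$, $G(\eta)$ and smooth functions. By \eqref{G2} and \eqref{ww}, this class is preserved by $\partial_t$, and by differentiation in $\vartheta$ along $(\vartheta\eta,\vartheta\psi)$. Apply Taylor's formula at $\vartheta=0$, estimating the remainder by \eqref{G1}. The coefficients are tempered because $G(0)f=-i\tanh(D)f_x$. The symbols are odd because $u$ is real and \eqref{ww} is invariant under $u(t,x)\mapsto u(-t,-x)$.
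\end{proof}

We write $f^y=f(\cdot+y)$. A multilinear operator is a superposition of products of translates of its arguments. We call the $L^1$ norm of the superposing kernel the \emph{kernel norm} of the symbol. Suppose $m$ is supported in $|\zeta|\lesssim1$, $\xm\gtrsim\mu$. We split it into unit cubes and put the two highest frequencies, which are comparable, in $L^2$. This gives
\begin{equation}\label{basic}
\|\cL_m(f_1,\dots,f_n)\|_{L^1}\lesssim\la\mu\ra^{C-2s}\prod\|f_i\|_{H^{s-C'}},\qquad \la\mu\ra^{C-2s}\le M^C\Lambda(\mu)^{-2},
\end{equation}
for any given $C'$, with $C$ depending on $C'$.

\section{Normal forms}\label{s:nf}

\subsection{The resonance analysis}
Two kinds of tuples will require attention.

\begin{definition}
Let $k\ge k_*$. A \emph{balanced point} at $\bk$ is a tuple made of $l\ge1$ copies of $\bk$ and $l$ copies of $\bar\bk$, in any order. A \emph{mean flow point} at $\bk$ is such a tuple with one additional \emph{zero mode} $(\pm,0)$. Both are called \emph{base points}.
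\end{definition}

\begin{lemma}\label{l:res}
a) Let $k\ge k_*$, $p\in\mathbb Z$ and $|\sigma p\,\omega(k)-\sigma'\omega(pk)|\lesssim\theta$. Then either $p=0$, or $|p|=1$ and $\sigma=\sigma'$.

b) Suppose three modes satisfy $\zeta=0$, $|\Omega|\lesssim\theta$ and $\xm\ge k_*$. Then after a permutation
\[
\sigma_1=\sigma_2,\qquad |\xi_3|\le k_*/10,\qquad |\xi_1|,|\xi_2|\ge k_*/3 .
\]
In this region of $\{\zeta=0\}$, the quotient $\Omega/\xi_3$ is smooth and bounded away from zero.
\end{lemma}

\begin{proof}
For $|p|\ge2$, concavity gives $|p|\omega(k)-\omega(|p|k)\ge2\omega(k_*)-\omega(2k_*)>0$. For $|p|=1$ and $\sigma\ne\sigma'$ the expression has size $2\omega(k)$. This proves a).

For b), let $|\xi_1|\ge|\xi_2|\ge|\xi_3|$. Then
\[
|\Omega|\ge\omega(|\xi_2|)+\omega(|\xi_3|)-\omega(|\xi_1|)=\int_0^{|\xi_3|}\omega'(z)-\omega'(|\xi_2|+z)\,dz .
\]
As $|\xi_2|\ge k_*/2$ and $\theta$ is small, this forces $|\xi_3|\le k_*/10$, and then $\sigma_1=\sigma_2$. Finally $\Omega/\xi_3=\sigma_3c(\xi_3)-v_{12}$, where $c(\xi_3)\ge\omega'(k_*/10)>\omega'(k_*/3)\ge|v_{12}|$.
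\end{proof}

\subsection{The normal form variables}
We remove the nonresonant terms, as well as the quadratic terms which generate the mean flow. We keep the action of long waves on short waves, whose removal would be singular.

\begin{proposition}\label{p:nf}
There is a function $U=u+\sum_{n=2}^{n_0}\cL_{\Phi_n}(u)$, with even tempered symbols $\Phi_n$, such that
\begin{equation}\label{U-eq}
\partial_tU_\sigma+i\sigma\omega(D)U_\sigma=\sum_{n=2}^{n_0}\cL_{\tF_n^\sigma}(U)+O_{H^{s-C}}(\epsilon^{n_0+1}).
\end{equation}
The symbols $\tF_n^\sigma$ are symmetric, odd, tempered and supported in $|\Omega-\sigma\omega(\zeta)|\le2\theta$. Moreover, $\tF_2^\pm$ vanish near all balanced points.
\end{proposition}

\begin{proof}
Let $\Omega_0=\Omega-\sigma\omega(\zeta)$. Adding $\cL_\Phi$, of degree $n$, to the $\sigma$ component of the unknown changes the nonlinearity of degree $n$ by $-i\Omega_0\Phi$. It does not affect lower degrees. So if $F_n$ is the current nonlinearity, the choice
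\[
\Phi=(1-\chi(\Omega_0/\theta))F_n/(i\Omega_0)
\]
replaces it by $\chi(\Omega_0/\theta)F_n$.

For $n=2$ we go further. In the region $\sigma_1=\sigma_2$, $|\zeta|\le2\theta$, $|\xi_1|\ge k_*/2$, the symbol $F_2$ vanishes on $\zeta=0$ by \eqref{parity}. By Lemma~\ref{l:res}b), $F_2/\Omega_0$ is then smooth and tempered. Using a symmetric even cutoff supported in this region, we remove $F_2$ near the balanced points as well.

We perform these steps for $n=2,\dots,n_0$ and discard terms of degree above $n_0$. Each step preserves temperedness and parity.
\end{proof}

We have $\|U\|_{H^{s-C}}\lesssim\epsilon$ and $\|U-u\|_{H^{s-C}}\lesssim\epsilon^2$. Inverting the transformation up to degree $n_0$, we see that $u$ and the functions in Lemma~\ref{l:exp} also have tempered expansions in $U$.

\section{The normal form densities}\label{s:dens}

\subsection{Control norms and weights}
Define the frequency localized pieces
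\[
U_{\bk,\rho}=\chi\big((D-k)/\rho\big)U_\sigma,\qquad U_{\sigma,\le\lambda}=\chi(D/\lambda)U_\sigma .
\]
For $0\le j\le J$, let $X_j$ be $\epsilon^2$ plus the supremum of $\Lambda(k)$ times the $L^2([0,T]\times\R)$ norm of the following functions, over $y\in\R$ and $\mu_j\le k\le M^2$:
\begin{itemize}
\item[(X1)] $\partial_x^3\big(U_{\bk,\theta}\overline{U^y_{\bk,\theta}}\big)$;
\item[(X2)] $U_{\bk,\tau}U^y_{\bk',\tau}$, where $\lambda_j/2\le k'\le k$ and $\bk'$ is at distance at least $d/2$ from $\bk$;
\item[(X3)] $U_{\bk,\tau}U^y_{\sigma',\le\lambda_j}$, where $\sigma'=\pm1$.
\end{itemize}
Bernstein's inequality gives the crude bound
\begin{equation}\label{crude}
X_j^2\lesssim M^C(1+T)\epsilon^4 .
\end{equation}

A symbol is \emph{resonant} if it is supported in $|\zeta|+|\Omega|\lesssim\theta$. We extend a symbol $q$ given on the hyperplane $\{\zeta=0\}$ by
\[
Eq(\xi)=\chi(\zeta/\tau)\,q\big(\xi-\zeta\rho(\xi)\big),\qquad
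\rho_i=\frac1n+\chi(\xi_i/\theta)-\frac1n\sum_{i'}\chi(\xi_{i'}/\theta).
\]
The extension preserves symmetry, parity and the order of vanishing at points of the hyperplane. It enlarges supports by $O(\tau)$. Within distance $O(d)$ of a mean flow point, it obtains the argument of $q$ by adjusting only the small frequency.

\begin{definition}
A symbol has \emph{weight at least $w$ at $\bk$} if it vanishes to order $w-2l$ at the balanced points at $\bk$ of degree $2l$, and to order $w-2l-4$ at the mean flow points at $\bk$ of degree $2l+1$.
\end{definition}

Thus each entry $\bk$ or $\bar\bk$ counts $1$, a zero mode counts $4$, and each order of vanishing counts $1$. The next lemma, proved in the Appendix, makes the heuristic count rigorous.

\begin{lemma}\label{l:multi}
Let $j<J$ and $\mu\gtrsim\lambda_j$. Let $q$ be a resonant symbol on $\{\zeta=0\}$, of degree $4\le n\le2n_0$, supported in $\xm\gtrsim\mu$. The following bounds hold uniformly when the arguments of $\cL_{Eq}$ are arbitrary translates of $U$.

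a) Suppose $q$ has weight at least $9$ at every $\bk$. If $n=4$, suppose also that $q$ vanishes within distance $\theta$ of the balanced points. Then
\[
\|\cL_{Eq}\|_{L^1_{t,x}}\lesssim M^Cr_0^{-1}\Lambda(\mu)^{-2}X_{j+1}^2 .
\]

b) Suppose $n\ge5$ and $q$ has weight at least $10$ at every $\bk$. Then
\[
\Big|\int_0^T\!\!\int\cL_{Eq}\,dx\,dt\Big|\lesssim M^C\epsilon^\kappa\Lambda(\mu)^{-2}X_{j+1}^2 .
\]
\end{lemma}

\subsection{The initial densities}
For $m=(m_n)_{2\le n\le n_0}$, let $\cX m$ be the symmetrized symbol of $\partial_t\cL_m(U)$, computed from \eqref{U-eq} and truncated at degree $n_0$. It is the sum of $-i\Omega m$ and of terms in which $\tF$ is substituted in one argument of $m$. If $m$ is even and resonant, then $\cX m$ is odd and resonant. A support condition $\xm\gtrsim\mu$ is also preserved. The restriction of $\cX m$ to $\{\zeta=0\}$ depends only on the restriction of $m$.

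We start from two types of symbols $m^0$, which we call \emph{seeds of level $j$}.

\medskip
\emph{1. Packet seeds.} Let $\lambda_j/2\le k\le M^2$, $\rho\in\{\theta,\tau\}$, and let $P$ be a real polynomial of degree at most $5$ with bounded coefficients. We take the symmetrization of the quadratic symbol
\[
1_{\sigma_1=\sigma_2=\sigma}\,P(\nu)\,\chi\Big(\frac{\xi_1-k}\rho\Big)\chi\Big(\frac{\xi_2+k}\rho\Big),\qquad\nu=\frac{\xi_1-\xi_2}2 .
\]
For $P=1$ the density is $|U_{\bk,\rho}|^2$. For these seeds we set $\mu=k$.

\medskip
\emph{2. The momentum seed.} The momentum equals $\sum_\sigma\sigma\int u_\sigma\,c(D)^{-1}u_\sigma\,dx$. Expressing it in terms of $U$ up to degree $n_0$, we obtain even symmetric symbols $p_n$ on $\{\zeta=0\}$. The momentum is conserved for all small smooth data, so comparing homogeneous terms gives $\cX p=0$. This writes $i\Omega p_n$ as a sum of substitutions in lower degree symbols, so by induction $p_n$ is supported in $|\Omega|\lesssim\theta$. We take
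\begin{align*}
m_2^0&=1_{\sigma_1=\sigma_2}\,\sigma_1\,\chi(\zeta/\theta)\prod_{i=1,2}c(\xi_i)^{-\frac12}\chi(\xi_i/\lambda_j),\\
m_n^0&=E\Big(p_n\prod_i\chi(\xi_i/\lambda_j)\Big),\qquad n\ge3,
\end{align*}
and set $\mu=\lambda_j$. On $\{\zeta=0\}$ we have $\cX m^0=\cX p=0$ whenever $\xm\le\lambda_j/n_0$.

\medskip
In both cases $m^0$ is even and resonant. The restriction of $\cX m^0$ to $\{\zeta=0\}$ has no quadratic part, and is supported in $\xm\gtrsim\mu\gg k_*$.

\subsection{The corrections}

\begin{proposition}\label{p:dens}
Let $m^0$ be a seed of level $j<J$. There are resonant symbols $m$ and $\fj$, depending linearly on $m^0$, with quadratic parts $m_2^0$ and $v_{12}m_2^0$, such that $\cM=\cL_m(U)$ and $\cJ=\cL_\fj(U)$ satisfy
\begin{equation}\label{df}
\partial_t\cM+\partial_x\cJ=\cR,
\end{equation}
\begin{equation}\label{df-bd}
\|\cM\|_{L^\infty_tL^1_x}\lesssim M^C\Lambda(\mu)^{-2}\epsilon^2,\qquad
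\|\cR\|_{L^1_{t,x}}\lesssim M^Cr_0^{-1}\Lambda(\mu)^{-2}X_{j+1}^2 .
\end{equation}
For packet seeds, $m$ and $\fj$ are supported in $\xm\gtrsim k$.
\end{proposition}

\begin{proof}
We add corrections of degrees $3$, $4$ and $6$, in this order. At each stage, $q$ denotes the restriction to $\{\zeta=0\}$ of $\cX$ applied to the current symbol. It is symmetric, odd, resonant and supported in $\xm\gtrsim\mu$. Adding a correction $Eb$ of degree $n$ changes $q_n$ by $-i\Omega b$ and leaves lower degrees unchanged.

\medskip
\emph{1. Degree three.} The symbol $q_3$ is supported in the region of Lemma~\ref{l:res}b). It vanishes on $\xi_3=0$ by \eqref{parity}. So $b_3=q_3/(i\Omega)$ is smooth, tempered and even, and this correction removes $q_3$.

\medskip
\emph{2. Degree four.} On the hyperplane, near a balanced point of degree $2l$, write the positive frequencies as $k'+\alpha_i$ and the negative ones as $-(k'+\alpha_i')$, with $\sum\alpha_i=\sum\alpha_i'=0$. Then $q_{2l}$ is symmetric in $\alpha$, symmetric in $\alpha'$, and changes sign when $\alpha$ and $\alpha'$ are exchanged.

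For $l=2$ it follows that $q_4$ vanishes on $\alpha_1=\pm\alpha_1'$. So it is divisible by $\alpha_1^2-\alpha_1'^2$. The function $\Omega$ is the product of $\alpha_1^2-\alpha_1'^2$ and a smooth factor comparable to $\sigma\omega''(k')$. We take $b_4=q_4/(i\Omega)$, multiplied by a symmetric even cutoff which is $1$ within distance $\theta$ of the balanced points and is supported within distance $O(\theta)$.

\medskip
\emph{3. Degree six.} For $l=3$ there are no nonzero symmetric linear forms in $\alpha$, and the only symmetric quadratic form is $|\alpha|^2$, up to a factor. The symmetries therefore give
\[
q_6=\mathfrak g(k')(|\alpha|^2-|\alpha'|^2)+O_3,\qquad
\Omega=\tfrac12\sigma\omega''(k')(|\alpha|^2-|\alpha'|^2)+O_3,
\]
where $O_3$ vanishes to third order at $\alpha=\alpha'=0$. We take $b_6=2\mathfrak g(k')/(i\sigma\omega''(k'))$, with a cutoff as above.

\medskip
Let $m$ be the corrected symbol. The final $q$ has $q_2=q_3=0$, and $q_4$ vanishes within distance $\theta$ of the balanced points. The symbol $q_6$ vanishes to third order at balanced points. By \eqref{parity}, $q_5$ and $q_8$ vanish at their base points. In the other degrees the weight is at least $10$ with no vanishing. So $q$ has weight at least $9$ at every $\bk$.

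Define $\fj$ by
\begin{equation}\label{flux}
\cX m+i\zeta\,\fj=Eq .
\end{equation}
This is possible because $Eq-\cX m$ vanishes on $\{\zeta=0\}$. Then \eqref{df} holds, where $\cR$ is the sum of $\cL_{Eq}(U)$, of terms of degree above $n_0$, and of terms containing the error in \eqref{U-eq}. The first is estimated by Lemma~\ref{l:multi}a). By \eqref{basic}, the others have $L^1_{t,x}$ norm $O(M^C\Lambda(\mu)^{-2}T\epsilon^{31})$, which suffices. The bound for $\cM$ also follows from \eqref{basic}.
\end{proof}

We also need to know that the construction does not lower weights.

\begin{lemma}\label{l:weight}
Fix a mode $\bk_0$ with $k_0\ge k_*$, and let $2\le w\le7$. Suppose that at $\bk_0$ the terms of even degree in $m^0$ have weight at least $w$, and those of odd degree have weight at least $w+1$. Then at $\bk_0$ the symbol $m$ has weight at least $w$, and $\fj-v(\bk_0)m$ has weight at least $w+1$.
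\end{lemma}

The hypothesis always holds with $w=2$.

\begin{proof}
Let $\cX'=\cX+iv(\bk_0)\zeta$. We first claim that if a symbol $m'$ satisfies the hypothesis, then $\cX'm'$ has weight at least $w+2$.

The linear part of $\cX'$ is multiplication by $-i(\Omega-v(\bk_0)\zeta)$. This vanishes to second order at balanced points and to first order at mean flow points, as required.

Now consider a substitution near a base point at $\bk_0$. A group of entries is fed into $\tF$, and $m'$ is evaluated at the tuple in which the group is replaced by a single merged mode. By Proposition~\ref{p:nf} and Lemma~\ref{l:res}a), $\tF$ vanishes nearby unless the merged mode is $\bk_0$, $\bar\bk_0$ or a zero mode. There are three cases.
\begin{itemize}
\item[(i)] The merged mode is $\bk_0$ or $\bar\bk_0$. Then the group has at least three entries or contains the zero mode. So it counts at least $3$, and we gain $2$.
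\item[(ii)] The merged mode is a zero mode, and the group contains the zero mode. Then the group counts at least $6$, and again we gain $2$.
\item[(iii)] The merged mode is a zero mode, and the group is a balanced point. If the group has two entries, $\tF$ vanishes nearby. Otherwise $\tF$ vanishes at that point by \eqref{parity}, so the group contributes at least $5$ and we gain $1$. If $m'$ is evaluated at a mean flow point, it has odd degree and this is enough. If not, the original tuple has a zero mode outside the group, and the weight is at least $5+4\ge w+2$.
\end{itemize}
This proves the claim.

Since $\cX'=\cX$ on the hyperplane, $q$ has weight at least $w+2$ as long as the current symbol satisfies the hypothesis. The corrections preserve the hypothesis. Indeed, $b_3$ is obtained by dividing by a function which vanishes to order exactly one, and $b_4$ by one which vanishes to order exactly two. The coefficient $\mathfrak g$ in $b_6$ is a second derivative of $q_6$. So $b_3$ has weight at least $w+1$, and $b_4,b_6$ have weight at least $w$. Finally, \eqref{flux} gives $i\zeta(\fj-v(\bk_0)m)=Eq-\cX'm$, and division by $\zeta$ costs one order.
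\end{proof}

\section{The bilinear estimates}\label{s:bi}

\begin{proposition}\label{p:bi}
We have $X_1^2\lesssim M^C\epsilon^4$. Consequently, for seeds of level $0$,
\begin{equation}\label{R-final}
\|\cR\|_{L^1_{t,x}}\lesssim M^C\Lambda(\mu)^{-2}\epsilon^{2+2\kappa}.
\end{equation}
\end{proposition}

\begin{proof}
We will show that
\begin{equation}\label{rec}
X_j^2\lesssim M^C\big(\epsilon^4+\epsilon^\kappa X_{j+1}^2\big),\qquad j<J .
\end{equation}
By \eqref{param}, each application gains $\epsilon^{\kappa/2}$. Since $(J-1)\kappa/2\ge14$, iterating down from \eqref{crude} proves the proposition.

Take two seeds of level $j$, the first being a packet seed at $\bk$, and let $(\cM,\cJ,\cR)$, $(\cM',\cJ',\cR')$ be given by Proposition~\ref{p:dens}. The time derivative of the interaction functional
\[
\iint_{x>x'}\cM(x)\cM'(x'+y)\,dx\,dx'
\]
is $\int\cJ\cM'^y-\cM\cJ'^y\,dx$, plus two terms containing $\cR$ and $\cR'$. We integrate in time and use \eqref{df-bd} together with $\epsilon^2r_0^{-1}=\epsilon^{2\kappa}$. This gives
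\begin{equation}\label{mor}
\Big|\int_0^T\!\!\int\cJ\cM'^y-\cM\cJ'^y\,dx\,dt\Big|\lesssim M^C\Lambda(k)^{-2}\big(\epsilon^4+\epsilon^\kappa X_{j+1}^2\big).
\end{equation}

The symbol of the integrand is resonant and supported in $\xm\gtrsim k$. At any $\bk_0$, with $v=v(\bk_0)$, it can be written as
\[
(\fj-vm)\otimes m'-m\otimes(\fj'-vm').
\]
Each factor is resonant and has degree at least two. So near a base point, a product vanishes unless both factors are evaluated near base points, and then their weights add. Thus, if the two seeds satisfy the hypothesis of Lemma~\ref{l:weight} with $w$ and $w'$, the integrand has weight at least $w+w'+1$ at $\bk_0$.

In each case below we arrange $w+w'=9$ at every $\bk_0$. Lemma~\ref{l:multi}b) then bounds all terms of degree at least five by the right hand side of \eqref{mor}. Hence \eqref{mor} holds for the quartic part alone, and it remains to show that this part is coercive.

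\medskip
\emph{1. Two separated packets.} Take the seeds $|f|^2$ and $|f'|^2$, where $f=U_{\bk,\tau}$ and $f'=U_{\bk',\tau}$ are as in (X2). For any $\bk_0$, one of the seeds vanishes near the base points at $\bk_0$. So we may take $\{w,w'\}=\{7,2\}$.

On the support of either seed, $v_{12}$ equals the velocity at the center plus an error of kernel norm $O(\tau\la k'\ra^{-3/2})$. By Cauchy--Schwarz, the quartic part is therefore
\[
\big(v(\bk)-v(\bk')\big)\|ff'^y\|_{L^2}^2+O\big(\tau\la k'\ra^{-\frac32}\big)\sup_{y'}\|ff'^{y'}\|_{L^2}^2 .
\]
By \eqref{omega}, $|v(\bk)-v(\bk')|\gtrsim\lambda_Jd\la k'\ra^{-3/2}$. We take the supremum over $y$ and absorb the error. This bounds (X2).

\medskip
\emph{2. A packet and the long waves.} Take $|f|^2$ with $f=U_{\bk,\tau}$, $k\ge\mu_j$, and the momentum seed. As $\lambda_j\ll\mu_j$, again one of the seeds vanishes near the base points at any given $\bk_0$.

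Let $f_\sigma=U_{\sigma,\le\lambda_j}$. The cutoff $\chi(\zeta/\theta)$ in the momentum seed can be dropped from the quartic part, because the other factor has frequency $O(\tau)$. On the support of the seed, $c=1$ and $v_{12}=\sigma$, up to errors of kernel norm $O(\lambda_j^2)$. So the quartic part is
\[
-\sum_\sigma\big(1-\sigma v(\bk)\big)\|ff_\sigma^y\|_{L^2}^2+O(\lambda_j^2)\sup_{\sigma,y'}\|ff_\sigma^{y'}\|_{L^2}^2 .
\]
Since $1-|v(\bk)|\gtrsim\mu_j^2$, we can absorb the error. This bounds (X3).

\medskip
\emph{3. Self-interaction.} Let $f=U_{\bk,\theta}$ with $k\ge\mu_j$. We use the corresponding packet seeds with polynomials $\nu^{5-i}$ and $\nu'^i$, where $\nu'=(\xi_3-\xi_4)/2$ refers to the second density. We add the six integrands with the coefficients of the binomial expansion of $(\nu-\nu')^5$.

The integrand is bilinear in the seeds. So at any $\bk_0$ we may instead expand $(\nu-\nu')^5$ in the products $(\nu-k_0)^{5-i}(\nu'-k_0)^i$. For these we have $w=7-i$ and $w'=2+i$, as desired.

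In the quartic part the arguments are $f,\bar f,f^y,\bar f^y$, and the symbol is $(\nu-\nu')^5(v_{12}-v_{34})$. On $\{\zeta=0\}$ we have $\nu-\nu'=\xi_1+\xi_4$, and
\[
v_{12}-v_{34}=\sigma\int_{-1/2}^{1/2}\omega'\big(\nu+z(\xi_1+\xi_2)\big)-\omega'\big(\nu'+z(\xi_1+\xi_2)\big)\,dz .
\]
Hence the symbol is $\sigma\omega''(k)(\xi_1+\xi_4)^6(1+e)$, where $e$, localized to the relevant cube, has kernel norm $O(\theta/\mu_j)$. The quartic part is thus
\[
\sigma\omega''(k)\Big(\|\partial_x^3(f\bar f^y)\|_{L^2}^2+O(\theta/\mu_j)\sup_{y'}\|\partial_x^3(f\bar f^{y'})\|_{L^2}^2\Big).
\]
We absorb the error once more. As $|\omega''(k)|^{-1}\lesssim M^C$, this bounds (X1) and proves \eqref{rec}.
\end{proof}

\section{High frequency energy estimates}\label{s:high}

Here we control the frequencies above $M$, where no loss of derivatives is allowed. Put $T_b=I+T_\beta$ and
\[
Z=|D|^s\big(T_b\eta+i|D|^{\frac12}\phi\big),\qquad \chi_i=1-\chi(2\cdot4^iD/M).
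\]
Thus $\chi_i$ is the identity on $|\xi|\ge4^{-i}M$. Only a number of values of $i$ which is independent of $\epsilon$ will be used.

\begin{proposition}\label{p:high}
For $t\in[0,T]$ we have $\|\chi_0Z(t)\|_{L^2}^2\le\|\chi_0Z(0)\|_{L^2}^2+O(\epsilon^3)$.
\end{proposition}

\subsection{Localized paradifferential bounds}
Fix a kernel $K\approx\la x\ra^{-2}$ whose Fourier transform is supported in $[-\theta,\theta]$. For example, convolve $\la x\ra^{-2}$ with a nonnegative Schwartz function with this Fourier support. The local size of the solution is measured by
\[
\varrho=K*|\la D\ra^{C_1}U|^2+\epsilon^{30}.
\]
Then $\varrho\lesssim\epsilon^2$. Also $\varrho$ is \emph{slowly varying}, by which we mean that $\varrho(x)/\varrho(x')$ is bounded by a fixed power of $\la x-x'\ra$. For a slowly varying weight $\varpi$, we write $f=O(\varpi)$ if this bound holds pointwise for $f$ and its first $C_2$ derivatives. We fix $C_2$ and then $C_1$ large, independently of $s$.

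A tempered symbol, divided by a large power of $\prod\la\xi_i\ra$, has a kernel bounded by $\prod\la y_i\ra^{-2}$. So a tempered expression of degree $n$ in $U$ is $O(\varrho^{n/2})$. In particular, the functions in Lemma~\ref{l:exp} are $O(\varrho^{1/2})$, and they differ from their linear parts in $u$ by $O(\varrho)$.

An \emph{operator of order $m$ with coefficients $f_1,\dots,f_p$} is a multilinear operator $z\mapsto\mathcal T(f_1,\dots,f_p;z)$ whose symbol $t(k;\xi)$ satisfies
\[
|\partial_k^\alpha\partial_\xi^{\alpha'}t|\lesssim\la k\ra^{C_{\alpha,\alpha'}}|\xi|^{m-\alpha'},
\]
and is supported in $|\xi|\gtrsim1$, $\sum|k_i|\le|\xi|/20$. The paraproduct cutoff leaves room in this support condition for the few compositions needed below. Orders add under composition. By the mean value theorem, a commutator has one order less, and in each of its terms some coefficient is differentiated.

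If $\mathcal T$ has order $0$ and $f_i=O(\varpi_i)$, then for slowly varying $\varpi$,
\begin{equation}\label{loc}
\|\varpi\,\mathcal Tz\|_{L^2}\lesssim\|\varpi\,\varpi_1\cdots\varpi_p\,z\|_{L^2}.
\end{equation}
To see this, take the Fourier transform of $t\prod\la k_i\ra^{-C_2}$ in $k$, with $C_2$ even. This gives
\[
\mathcal Tz=\int\prod_i(\la D\ra^{C_2}f_i)^{y_i}\;t_y(D)z\,dy,
\]
where the $t_y$ are multipliers of order zero whose seminorms decay like a large power of $\la y\ra^{-1}$. Such multipliers are bounded on $L^2$ with slowly varying weights, since their kernels decay rapidly away from the origin.

\subsection{The paradifferential normal form}
We write $f\equiv f'$ if the dyadic piece of $f-f'$ at each frequency $\mu\ge1$ has $L^2$ norm $O(\epsilon\mu^{C-2s})$. The following is the paralinearization of \cite{AM,ABZ}. We need a remainder of high regularity, so we include a proof in the Appendix.

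\begin{lemma}\label{l:para}
We have
\[
\eta_t+\partial_xT_V\eta-|D|\phi\equiv0,\qquad \phi_t+T_V\phi_x+T_a\eta\equiv0 .
\]
\end{lemma}

Let $\cA=i|D|^{\frac12}+\cA_1$, where $\cA_1$ is the skew-adjoint part of $T_V\partial_x+iT_\beta|D|^{\frac12}$.

\begin{lemma}\label{l:Y}
For each $i$ there is a function $Y_i$, with frequencies $\gtrsim4^{-i}M$, such that for slowly varying $\varpi$
\begin{align}
\|\varpi(Y_i-\chi_iZ)\|_{L^2}&\lesssim\epsilon\|\varpi\chi_{i+1}Z\|_{L^2},\label{Y1}\\
\|\varrho^{-\frac12}(\partial_t+\cA)Y_i\|_{L^2}&\lesssim\|\varrho^{\frac12}\chi_{i+1}Z\|_{L^2}+\epsilon^{30}.\label{Y2}
\end{align}
\end{lemma}

\begin{proof}
Let $z_1=T_b\eta$ and $z_2=|D|^{1/2}\phi$. We have $T_a\eta\equiv T_bz_1$ and $\eta\equiv T_{1/(1+\beta)}z_1$. Lemma~\ref{l:para} then gives
\begin{align*}
(\partial_t+T_V\partial_x)z_1-T_b|D|^{\frac12}z_2&\equiv\big(T_{\beta_t}-T_bT_{V_x}+[T_V\partial_x,T_\beta]\big)\eta,\\
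(\partial_t+T_V\partial_x)z_2+T_b|D|^{\frac12}z_1&\equiv-[|D|^{\frac12},T_V]\phi_x-[|D|^{\frac12},T_\beta]z_1 .
\end{align*}
The right hand sides are operators of order $0$ applied to $(z_1,z_2)$. We commute with $|D|^s$, and pass to the skew-adjoint part $\cA$. At frequencies $\gtrsim M$ the result is
\[
(\partial_t+\cA)Z=\cB Z+\cB'\bar Z+O_{L^2}(\epsilon^{100}),
\]
where we used \eqref{param}. Here $\cB$ and $\cB'$ are sums of operators of order $0$. Each of these has one coefficient among $V_x,\beta_x,\beta_t$, and any other coefficients are $O(\varrho^{1/2})$.

Commuting with $\chi_i$ adds terms of the same kind. From now on all operators only see $\chi_{i+1}Z$. We replace the coefficients by their linear parts in $u$ and drop terms with two coefficients. By \eqref{loc}, the errors satisfy \eqref{Y2}.

The linear parts of $V_x$, $\beta_x$ and $\beta_t$ are $x$ derivatives of tempered multipliers applied to $u$. So we are left with operators with coefficient $u_\sigma$, acting on $Z$ and $\bar Z$, with symbols $k\,t_\sigma(k;\xi)$ and $k\,t_\sigma'(k;\xi)$, where $t_\sigma,t'_\sigma$ have order $0$. Set $Y_i=\chi_iZ+\cC Z+\cC'\bar Z$, where $\cC$ and $\cC'$ have coefficient $u_\sigma$ and symbols
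\[
\frac{ik\,t_\sigma}{|\xi+k|^{\frac12}-|\xi|^{\frac12}-\sigma\omega(k)},\qquad
\frac{ik\,t'_\sigma}{|\xi+k|^{\frac12}+|\xi|^{\frac12}-\sigma\omega(k)},
\]
summed over $\sigma$. For $|k|\le|\xi|/20$, the first denominator is $k$ times a function of size $c(k)$, and the second has size $|\xi|^{1/2}$. So $\cC$ has order $0$ and $\cC'$ has order $-\frac12$. Now \eqref{Y1} follows from \eqref{loc}.

By construction, the terms linear in $u$ cancel in $(\partial_t+\cA)Y_i$. Each remaining term has two coefficients or a coefficient $O(\varrho)$. Only the terms containing $\cA_1$ might have positive order, namely
\[
[\cA_1,\cC]Z\qquad\text{and}\qquad\cA_1\cC'\bar Z-\cC'\overline{\cA_1Z}.
\]
The first has order $0$. In the second, the $V$ part of $\cA_1$ is a real operator and yields a commutator. The $\beta$ part has order $\frac12$, which is compensated by $\cC'$. Thus \eqref{Y2} follows from \eqref{loc}.
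\end{proof}

\subsection{The ghost weight}
\begin{proof}[Proof of Proposition~\ref{p:high}]
Let
\[
Q_i=\sup_y\int_0^T\!\!\int\varrho^y|\chi_iZ|^2\,dx\,dt .
\]
We will show that
\begin{equation}\label{Qrec}
Q_i\lesssim M^C\epsilon^4+M^{-\frac14}Q_{i+1}.
\end{equation}
Since $Q_i\lesssim T\epsilon^4$, iterating this $\lceil56/\delta\rceil$ times gives $Q_1\lesssim M^C\epsilon^4$. As $\cA$ is skew-adjoint, \eqref{Y1} and \eqref{Y2} then show that $\|Y_0\|_{L^2}^2$ varies by $O(M^C\epsilon^4)$. One more use of \eqref{Y1} proves the proposition.

To prove \eqref{Qrec}, consider the functions $f=U_{\sigma,\le\lambda_0}$, and the functions $f=U_{\bk,\tau}$ with $k\in\tau\mathbb Z$, $\lambda_0/2\le k\le2L$. The frequencies of $U$ above $L$ are negligible by \eqref{param}. Hence
\begin{equation}\label{rho-f}
\varrho\lesssim L^C\sum_fK*|f|^2+\epsilon^{30}.
\end{equation}
For each $f$, take the corresponding level $0$ seed, which is the momentum seed or $|f|^2$. Define
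\[
\gamma=K*\int_{-\infty}^{x+y}\cM(t,x')\,dx' .
\]
This weight has frequencies at most $\theta$. By \eqref{df}, \eqref{df-bd} and \eqref{R-final},
\begin{gather*}
|\gamma|\lesssim M^C\epsilon^2,\qquad\gamma_x=O(\varrho^y),\\
\gamma_t=-K*\cJ_2^y+O(\epsilon\varrho^y)+O_{L^1_tL^\infty_x}(M^C\epsilon^2),
\end{gather*}
where $\cJ_2$ is the quadratic part of the flux. We compute
\[
\frac d{dt}\int\gamma|Y_i|^2\,dx=\int\gamma_t|Y_i|^2\,dx+\la[\cA,\gamma]Y_i,Y_i\ra+2\operatorname{Re}\la\gamma(\partial_t+\cA)Y_i,Y_i\ra .
\]
The commutator $[i|D|^{1/2},\gamma]$ has order $-\frac12$ and coefficient $\gamma_x$. The commutator $[\cA_1,\gamma]$ has order $0$, with coefficients $\gamma_x$ and one of $V,\beta$. By \eqref{loc}, the middle term is therefore $O(M^{-1/2}+\epsilon)\int\varrho^y|Y_i|^2dx$. Integrating in time and using Lemma~\ref{l:Y}, we get
\[
\Big|\int_0^T\!\!\int(K*\cJ_2^y)|Y_i|^2\,dx\,dt\Big|\lesssim M^C\epsilon^4+\big(M^{-\frac12}+M^C\epsilon\big)Q_{i+1}.
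\]

For a packet seed, $\cJ_2=v(\bk)|f|^2$ up to an error of relative kernel norm $O(\tau)$, and $|v(\bk)|\gtrsim L^{-1/2}$. For the momentum seed, the cutoff $\chi(\zeta/\theta)$ is removed by $K$, and $\cJ_2=\sum_\sigma U_{\sigma,\le\lambda_0}^2$ up to an error of kernel norm $O(\lambda_0^2)$. We take the supremum over $y$ and absorb these errors as in Section~\ref{s:bi}. This bounds the integral of $(K*|f|^2)^y|Y_i|^2$, at the cost of a factor $L^{1/2}$. Summing over $f$ and using \eqref{rho-f}, \eqref{Y1} and \eqref{param}, we obtain \eqref{Qrec}.
\end{proof}

\section{Proof of the main result}\label{s:proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
We first improve the bound in \eqref{boot}. In this proof $A$ denotes constants which are independent of $C_0$. Let $u^\sharp=(\eta,c(D)\phi_x)$, so that $\cN_s\approx\|u^\sharp\|_{H^s}$ by \eqref{equiv}.

\medskip
\emph{1. Frequencies below $1$.} By \eqref{G1} and conservation of energy, $\|u(t)\|_{L^2}\le A\epsilon$.

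\medskip
\emph{2. Frequencies between $1$ and $2M$.} Integrate \eqref{df} for the seed $|U_{\bk,\theta}|^2$. The terms of degree at least three in $\cM$ are estimated by \eqref{basic}, and $\cR$ by \eqref{R-final}. This gives
\[
\Lambda(k)^2\|U_{\bk,\theta}(t)\|_{L^2}^2\le\Lambda(k)^2\|U_{\bk,\theta}(0)\|_{L^2}^2+O(M^C\epsilon^{2+2\kappa}).
\]
We sum over $\sigma$ and over the $O(M)$ values $k\in1+\theta\mathbb Z$, $1\le k\le3M$. The differences $U-u$ and $\phi_x-\psi_x$ are $O(\epsilon^2)$ in $H^{s-C}$. So after applying $\Lambda(D)$ they are $O(M^C\epsilon^2)$ in $L^2$. Together with the first step and \eqref{param}, we obtain
\[
\|1_{|D|\le2M}\,u^\sharp(t)\|_{H^s}^2\le A\epsilon^2+O(\epsilon^{2+\kappa}).
\]

\medskip
\emph{3. Frequencies above $M$.} We have $\|T_\beta\eta\|_{H^s}\lesssim\epsilon^2$. So Proposition~\ref{p:high} gives
\[
\|\chi_0u^\sharp(t)\|_{H^s}^2\le A\epsilon^2+O(\epsilon^3).
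\]

\medskip
Altogether, $\cN_s(t)\le A\epsilon$ on $[0,T]$ once $\epsilon$ is small in terms of $C_0$. We choose $C_0=2A$. The local theory and a continuity argument now prove the theorem for smooth data and $0\le t\le r_0^{-7}$, and $r_0^{-7}\ge\epsilon^{-N}$.

For general data, we truncate $(\eta,\psi)$ smoothly in frequency. This changes $\cN_s$ by at most a constant factor, since the commutator of the truncation with $T_B$ gains one derivative and $B$ changes in $L^\infty$ by at most $O(\epsilon)$ times the inverse of the truncation frequency. The resulting smooth solutions obey uniform bounds. A subsequence converges to a solution with the same bound, and this solution is unique by the local theory. Negative times follow by time reversal.
\end{proof}

\appendix

\section{Multilinear estimates}

\subsection{Proof of Lemma~\ref{l:multi}}
Split $Eq$ smoothly into cubes of side $\tau$. Consider first the cubes whose center has a coordinate larger than $M^2$. By \eqref{basic}, they contribute $O(T\epsilon^4M^{2(C-2s)})$, which is acceptable by \eqref{param}. There are $O(M^C)$ other cubes, so it suffices to treat one of them. Let $k_1\gtrsim\mu$ be the largest frequency at its center, in absolute value, and put
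\[
\mathsf X=M^C\Lambda(\mu)^{-1}X_{j+1}.
\]

\medskip
\emph{1. Classification.} We claim that one of the following holds for the center of the cube.
\begin{itemize}
\item[(T)] There are two disjoint pairs of modes. In each pair the distance is at least $d$, and one frequency is $\gtrsim k_1$.
\item[(B)] The center is within $O(d)$ of a base point at some $\bk$, with $k_1\lesssim k\le k_1$.
\end{itemize}
Since $|\zeta|\lesssim\tau$, the second largest frequency is at least $k_1/n$. If two frequencies are below $k_1/(2n)$, we pair them with the two largest, and (T) holds. Otherwise every pair contains a frequency of size at least $k_1/(2n)$.

Assume then that (T) fails. Either all distances are less than $d$, or some pair, say $\{1,2\}$, has distance at least $d$. In the latter case the modes $3,\dots,n$ are within distance $d$ of each other. One of the modes $1,2$ is within $2d$ of mode $3$, since otherwise the pairs $\{1,3\}$ and $\{2,4\}$ would give (T). So in any case all modes but one are within distance $2d$ of some $\bk$, with $k_1\lesssim k\le k_1$.

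The remaining mode has frequency $-pk+O(d)$ for some integer $p$, and
\[
\Omega=\sigma p\,\omega(k)-\sigma'\omega(pk)+O(d).
\]
As $q$ is resonant, Lemma~\ref{l:res}a) gives (B).

\medskip
\emph{2. The transversal case.} The symbol has kernel norm $O(M^C)$, so we may consider a product of translates of localized pieces of $U$. Each of the two pairs is bounded in $L^2_{t,x}$ by $\mathsf X$, using (X2) or (X3) at level $j+1$. This is allowed since $k_1\gtrsim\lambda_j\gg\mu_{j+1}$. The other factors are $O(\epsilon)$ in $L^\infty$. The result is $O(M^C\epsilon^{n-4}\mathsf X^2)$ in $L^1$, which suffices for both a) and b).

\medskip
\emph{3. Reduction near a base point.} By hypothesis, case (B) does not occur for $n=4$. So the base point is balanced with $l\ge3$, or is a mean flow point with $l\ge2$. The $2l$ arguments near $\bk$ and $\bar\bk$ may be replaced by translates of $f=U_{\bk,\theta}$ and of $\bar f$.

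Let $P_r$, for $r\in2^{\mathbb N}r_0$, be Littlewood--Paley projections, with $P_{r_0}$ including all lower frequencies. For $H=f^y\bar f^{y'}$ we have
\begin{equation}\label{pair}
\|P_rH\|_{L^2_{t,x}}\lesssim r^{-3}\mathsf X,\qquad\|P_{\lesssim r}H\|_{L^\infty}\lesssim r\epsilon^2 .
\end{equation}
The second bound is Bernstein's inequality, and for $r>r_0$ the first is (X1). For $r=r_0$, Bernstein's inequality gives the bound $(Tr_0)^{1/2}\|f\|^2_{L^\infty L^2}$, and $(Tr_0)^{1/2}\le r_0^{-3}$. This is where the precise restriction on $T$ is used.

Let $\alpha\in\R^{2l-1}$ be the differences between the absolute values of the $2l$ frequencies near $\pm k$. Let $p\ge0$ be the order of vanishing required by the weight hypothesis. Then $Eq$ vanishes to order $p$ on $\{\alpha=0\}$. In the mean flow case this holds for all values of the small frequency, by our choice of $E$.

Decompose into regions $|\alpha|\approx r$ with $r_0<r\lesssim1$, and the region $|\alpha|\lesssim r_0$, for which we put $r=r_0$. There are $O(\log\epsilon^{-1})=O(M)$ regions. Each piece of the symbol has size $M^Cr^p$. It is smooth at scale $r$ in $\alpha$, and at scale $\tau$ in the other variables. So its kernel norm is $O(M^Cr^p)$.

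On such a piece, the sum of any positive and any negative frequency is $O(r)$. These sums determine $\alpha$. So for $r>r_0$, after a further partition of unity at scale $r$, we may assume that a specific one has size $r$. We match the positive with the negative frequencies, beginning with this pair. It remains to estimate
\[
r^pH_1H_2\cdots H_l,\qquad H_i=f^{y_i}\bar f^{y_i'},
\]
multiplied in the mean flow case by a translate of $U_{\sigma',\le\lambda_{j+1}}$. Before separating variables, we may insert a projection to frequency $\approx r$ on $H_1$ (to frequency $\lesssim r_0$ if $r=r_0$), and $P_{\lesssim r}$ on any of the other $H_i$.

\medskip
\emph{4. The balanced case.} Decompose $H_2,\dots,H_l$ dyadically, and let $r'$, with $r_0\le r'\lesssim r$, be the highest of their frequencies. We put $H_1$ and the factor at frequency $r'$ in $L^2$, and the others in $L^\infty$. By \eqref{pair}, the $L^1$ norm is at most
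\[
r^{p-3}\,r'^{\,l-5}\,\epsilon^{2(l-2)}\,\mathsf X^2 .
\]
For $l\ge5$ and $p=0$, the factor in front of $\mathsf X^2$ is $O(\epsilon^6r_0^{-3})=O(\epsilon^{6\kappa})$. This suffices for both parts.

In a) the other cases are $(l,p)=(3,3)$ and $(4,1)$. The factor is then at most $\epsilon^2r_0^{-2}$, respectively $\epsilon^4r_0^{-3}$, and both are at most $r_0^{-1}$.

In b) we integrate in $x$, so only $r'\approx r$ contributes. The cases are $(l,p)=(3,4)$ and $(4,2)$. The factor is $\epsilon^2/r$, respectively $(\epsilon^2/r)^2$, and both are at most $\epsilon^{2\kappa}$.

\medskip
\emph{5. The mean flow case.} We do not project $H_2$. Instead we group its first factor, localized at scale $\tau$, with the long wave. By (X3), their product is bounded in $L^2_{t,x}$ by $\mathsf X$. The function $H=H_1H_3\cdots H_l$ has frequency $O(r)$, so
\[
\iint|f^{y_2'}|^2|H|^2=\iint P_{\lesssim r}\big(|f^{y'_2}|^2\big)|H|^2\lesssim r\epsilon^2\,(r\epsilon^2)^{2(l-2)}\,r^{-6}\mathsf X^2 .
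\]
The $L^1$ norm of the full expression is therefore at most
\[
r^{p-3}(r\epsilon^2)^{l-\frac32}\mathsf X^2=(\epsilon^2/r)^{l-\frac32}\,r^{2l+p-6}\,\mathsf X^2 .
\]
If the weight is at least $w\in\{9,10\}$, then $2l+p-6\ge w-10$. Since $l\ge2$, the bound is $O(\epsilon^\kappa r_0^{w-10}\mathsf X^2)$, as required in both parts. \qed

\subsection{Proof of Lemma~\ref{l:para}}
We use the standard rules of paradifferential calculus \cite{B}. For functions in $H^{s-C}$, the remainders $ff'-T_ff'-T_{f'}f$, $(T_fT_{f'}-T_{ff'})f''$ and $F(f)-T_{F'(f)}f$, for smooth $F$ with $F(0)=0$, are bounded in $H^{2s-C}$.

Let $q(x,z)$, for $-\frac12\le z\le0$, be the holomorphic velocity potential evaluated at the point $x+i(z+\eta(x))$. The derivatives $q_x,q_z,q_{xz},q_{zz}$ are $O(\epsilon)$ in $L^\infty_zH^{s-C}_x$. The Cauchy--Riemann equations read
\[
q_x+(i-\eta_x)q_z=0 .
\]
Put $\fq=q-T_{q_z}\eta$. Paralinearizing gives $q_x+T_{i-\eta_x}q_z-T_{q_z}\eta_x\equiv0$, uniformly in $z$. Hence
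\[
\fq_x+T_{i-\eta_x}\fq_z\equiv-T_{q_{xz}+(i-\eta_x)q_{zz}}\eta=0 .
\]
It follows that $\fq_z+T_e\fq_x\equiv0$, where $e=(i-\eta_x)^{-1}=-i+O(\epsilon)$.

Let $\fq_\mu$ be the dyadic piece of $\fq$ at large \emph{positive} frequency $\mu$, and let $\tilde\fq_\mu$ be a slightly wider piece. Commuting the projection with $T_e$, we get for some $c_0>0$
\[
\partial_z\|\fq_\mu\|_{L^2}+c_0\mu\|\fq_\mu\|_{L^2}\lesssim\|\tilde\fq_\mu\|_{L^2}+\epsilon\mu^{C-2s}.
\]
Thus a bound $\|\fq_\mu\|_{L^2}\lesssim\epsilon\mu^{-m}$ on $[z_0,0]$, with $m\le2s-C$, improves by one power of $\mu$ on $[z_1,0]$ for any $z_1>z_0$. After finitely many steps we conclude that the positive frequency part of $\fq(\cdot,0)$ is $\equiv0$.

At $z=0$ we have $q=\psi+i\Theta$, with $\Theta_x=-G(\eta)\psi$, and $q_z=B+iV$. Therefore
\[
\fq=\phi+i(\Theta-T_V\eta).
\]
Both $\phi$ and $\Theta-T_V\eta$ are real, so $\Theta-T_V\eta\equiv i\operatorname{sgn}(D)\phi$. Differentiating gives the first equation.

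The nonlinearity in the second equation of \eqref{ww} is a smooth function of $(\psi_x,\eta_x,\eta_t)$, with partial derivatives $(-V,BV,B)$. So
\[
\psi_t\equiv-\eta-T_V\psi_x+T_{BV}\eta_x+T_B\eta_t .
\]
Substituting $\psi=\phi+T_B\eta$ gives $\phi_t\equiv-T_V\phi_x-\eta-T_{B_t+VB_x}\eta$, which is the second equation. \qed

\end{document}
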